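\documentclass[11pt, letterpaper]{article}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem*{remark}{Remark}
\newtheorem*{question}{Question}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cJ}{\mathcal{J}}

\begin{document}

\title{Random averaging on sets sparser than the squares}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Select each element $g$ of $\Z^d$, or of any group with polynomial growth of degree $d$, independently with probability about $|g|^{-\gamma}$. We show that for $\gamma<2d/3$ the selected set almost surely satisfies an $L^1$ pointwise ergodic theorem. The range known before was $\gamma<d/2$, together with $\gamma=1/2$ on the integers. In particular, random sequences of integers growing like $k^c$ are universally $L^1$-good for all $1<c<3$. We do not settle the range $2d/3\le\gamma<d$, where we obtain convergence only on $L\log\log L$. In the opposite direction, we show that selecting integers with probabilities $n^{-1+o(1)}$ almost surely gives an $L^1$-bad sequence.
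\end{abstract}

\tableofcontents

\section{\bf Introduction}

\subsection{Pointwise ergodic theorems along random sets}

An increasing sequence of integers $\{a_k\}$ is called \emph{universally $L^p$-good} if the averages
\[
\frac1N\sum_{k=1}^N f(T^{a_k}x)
\]
converge almost everywhere whenever $T$ is an invertible measure-preserving transformation of a probability space and $f\in L^p$. To learn how a typical sparse sequence behaves, one keeps each $n\in\N$ independently with probability $\sigma_n$. Bourgain \cite{Bou} showed that for $p>1$ the result is almost surely $L^p$-good for $\sigma_n=n^{-\gamma}$ with any $0<\gamma<1$, in which case $a_k\approx k^{1/(1-\gamma)}$. He could even take $\sigma_n=(\log\log n)^{B}/n$ with $B=B(p)$ large.

Much less is known in $L^1$, where the squares are bad by a theorem of Buczolich and Mauldin \cite{BM}. Urban and Zienkiewicz \cite{UZ} brought to this problem the $L^2$ method of Fefferman \cite{Fef} and Christ \cite{Ch88}, and LaVictoire \cite{LaV} used it to prove that the random sequence is $L^1$-good for $\gamma<1/2$. His argument needs the differences $a_k-a_l$ to cover an interval evenly, which is impossible for a sequence sparser than the squares. Christ \cite{Ch11} obtained the weak $(1,1)$ maximal inequality for certain algebraic sequences of arbitrarily high polynomial growth, and recorded the random case $\gamma\ge1/2$ as an open problem.

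Krause and Sun \cite{KS} later made the convergence quantitative for $\gamma<1/2$. Very recently, Burstein, Catani and Krause \cite{BCK} settled the case $\gamma=1/2$. They reduce the maximal inequality to an $\ell^2$ estimate for indicators of sparse sets, and they prove that estimate by replacing each set with a small random sample of its points. They also suggest, without proof, that their strategy may extend to $\gamma<2/3$.

\subsection{Random averages over discrete groups}

Throughout, $G$ is an infinite, finitely generated, virtually nilpotent group with identity $e$, and $|g|$ is the word length with respect to a finite symmetric generating set. When $G=\Z^d$, we also allow $|g|$ to be the Euclidean norm. Put $B(t)=\{g:|g|\le t\}$. By theorems of Bass \cite{Bass} and Pansu \cite{Pan}, there are an integer $d\ge1$ and a constant $c_G>0$ with
\begin{equation}\label{growth}
\lim_{t\to\infty}\frac{\#B(t)}{t^d}=c_G.
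\end{equation}
By an \emph{action} we mean a family $\{T_g\}_{g\in G}$ of measure-preserving transformations of a probability space $(X,m)$ with $T_gT_h=T_{gh}$. Tempelman's theorem \cite{Tem} and (\ref{growth}) imply that the averages of $f(T_gx)$ over $g\in B(t)$ converge a.e.\ as $t\to\infty$, for every action and every $f\in L^1(X)$.

\begin{definition}
A \emph{profile} is a nonincreasing function $\pi:[0,\infty)\to(0,1]$ such that
\begin{equation}\label{profile}
\liminf_{t\to\infty}\frac{\pi(2t)}{\pi(t)}>2^{-d}.
\end{equation}
The \emph{random set with profile $\pi$} is the set $\cS\subset G$ that contains each $g$ independently with probability $\pi(|g|)$. For $G=\Z$ we also allow the \emph{one-sided} version, in which only positive integers are selected.
\end{definition}

The basic example is $\pi(t)=\min(1,t^{-\gamma})$ with $0<\gamma<d$. We list $\cS$ as $a_1,a_2,\dots$ in any order for which $|a_k|$ is nondecreasing, and write
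\[
A_Nf(x):=\frac1N\sum_{k=1}^Nf(T_{a_k}x).
\]
LaVictoire, Parrish and Rosenblatt \cite{LPR} proved that for $\gamma<d/2$ these averages almost surely converge a.e., for all actions and all $f\in L^1$, both on $\Z^d$ and on general $G$.

\subsection{Results}

Our main result replaces $d/2$ by $2d/3$. We state it first for the ``speckled'' random subsets of $\Z^d$ considered in \cite[Theorem 1.1]{LPR}.

\begin{thm}\label{Zd}
Let $0<\gamma<2d/3$. Select the points $\vec n\in\Z^d$ independently, with probability $2^{-\gamma j}$ when $2^j\le|\vec n|<2^{j+1}$. Then, with probability $1$, the averages $A_Nf$ converge a.e.\ for every $\Z^d$-action and every $f\in L^1(X)$.
\end{thm}

This is a special case of the next theorem, which holds on every $G$ and comes within a logarithmic factor of the exponent $2d/3$.

\begin{thm}\label{main}
Let $\pi$ be a profile such that
\begin{equation}\label{hyp}
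\pi(t)\ge t^{-2d/3}(\log t)^7\qquad\text{for all large }t.
\end{equation}
Then the following holds with probability $1$. There is a constant $C_\cS$ such that for every action of $G$ and every $f\in L^1(X)$,
\[
m\{x:\sup_N|A_Nf(x)|>\lambda\}\le\frac{C_\cS}{\lambda}\|f\|_1\qquad\text{for all }\lambda>0,
\]
and $A_Nf$ converges a.e.
\end{thm}

On the integers, Theorem \ref{main} covers random sequences with $a_k\approx k^c$ for all $1<c<3$, and even those with $a_k\approx k^3(\log k)^{-21}$. This answers Christ's question for $1/2<\gamma<2/3$ and confirms the suggestion made in \cite{BCK}.

The difficulty is a single logarithm. Suppose that about $r$ points are selected at scale $2^j$. Christ's argument in \cite{Ch11} puts the values of a function above $r$ into an exceptional set, and it handles the rest provided that the centered average has $\ell^2$ operator norm $O(r^{-1/2})$. For a random set the available bound is $O((j/r)^{1/2})$, which leaves the values between $r/j$ and $r$ untreated. These values are taken on sets $E$ of at most about $j2^{dj}/r$ points, so one must remove the factor $j$ for all such $E$ simultaneously.

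This reduction, and the idea of sampling from $E$, are both in \cite{BCK}. Alon and Pham \cite{AP} use a related sampling argument for random Cayley graphs. Our way of carrying it out is to truncate the number of translates of $E$ that cover a point, and then to use positivity. The sample then only has to avoid \emph{undercounting} the edges of a certain bipartite graph, and a second moment computation shows that about $(\#E)^{1/2}$ points suffice for this. Neither commutativity nor the Fourier transform is needed.

The statement one would most like is Theorem \ref{Zd} for all $\gamma<d$. We have not been able to prove or disprove it. In that range we record the following, which needs no sampling and is a direct consequence of Christ's decomposition.

\begin{thm}\label{loglog}
For every profile, with probability $1$, the averages $A_Nf$ converge a.e.\ for every action of $G$ and every $f$ with $\int_X|f|\log\log(16+|f|)\,dm<\infty$.
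\end{thm}

Finally, we show that the $L^1$ theory, unlike the $L^p$ theory, cannot go beyond polynomial growth.

\begin{thm}\label{bad}
Select each $n\in\N$ independently with probability $\sigma_n$, where $\sum_n\sigma_n=\infty$ and $\sigma_n=O(n^{-1+\epsilon})$ for every $\epsilon>0$. Then the following holds with probability $1$. For every invertible ergodic transformation of a nonatomic standard probability space, there is an $f\in L^1$ such that $\sup_N|A_Nf|=\infty$ on a set of positive measure.
\end{thm}

Section \ref{single} contains the estimate for sparse sets. Theorems \ref{main} and \ref{loglog} are proved in Section \ref{actions}, and Theorem \ref{bad} in Section \ref{super}.

\section{\bf Random Sets at a Single Scale}\label{single}

Fix a profile $\pi$. In this section $C$ and $c$ denote positive constants that depend only on $G$, its length function and $\pi$. We use the convolution
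\[
\varphi\ast\kappa(y)=\sum_{u\in G}\varphi(yu^{-1})\kappa(u)=\sum_{x\in G}\varphi(x)\kappa(x^{-1}y),
\]
which commutes with left translations of $\varphi$. For $j\ge1$, define
\begin{gather*}
S_j:=\{g\in\cS:2^{j-1}<|g|\le2^j\},\qquad \sigma_j(g):=\P(g\in S_j),\qquad \eta_j:=\ind_{S_j}-\sigma_j,\\
p_j:=\pi(2^{j-1}),\qquad r_j:=p_j\,\#B(2^j).
\end{gather*}
Thus $\sigma_j\le p_j$ and $\sum_g\sigma_j(g)\le r_j$. By (\ref{growth}) and (\ref{profile}), there is $b>1$ such that
\begin{equation}\label{geometric}
\frac{r_{j+1}}{j+1}\ge b\,\frac{r_j}{j}\qquad\text{for all large }j.
\end{equation}
In particular, $r_j$ itself grows at least geometrically. The hypothesis (\ref{hyp}) will be used only through its consequence
\begin{equation}\label{cubic}
p_jr_j^2\ge c\,j^{21}.
\end{equation}
Let $C_0:=\sup_j\#B(2^{j+1})/\#B(2^j)$. Our goal is the following estimate.

\begin{prop}\label{key}
Assume (\ref{hyp}). With probability $1$, the following holds for all large $j$. If $E\subset zB(2^{j+1})$ for some $z\in G$, and $p_j\#E\le C_0j$, then
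\[
\sum_{y\in G}\min\big(|\ind_E\ast\eta_j(y)|,\,j\big)^2\le Cr_j\,\#E.
\]
\end{prop}

\subsection{Consequences of Bernstein's Inequality}

We use Bernstein's inequality in its matrix form \cite[Theorem 1.6]{Tro}. Let $X_u$ be finitely many independent $d_1\times d_2$ random matrices with $\E X_u=0$ and $\|X_u\|\le1$. If $\sum\E X_uX_u^*$ and $\sum\E X_u^*X_u$ both have norm at most $w$, then
\begin{equation}\label{bernstein}
\P\Big(\Big\|\sum_uX_u\Big\|\ge s\Big)\le(d_1+d_2)\exp\Big(-\frac{s^2/2}{w+s/3}\Big).
\end{equation}
The case $d_1=d_2=1$ is the scalar inequality.

For $Y\subset G$ and $t\ge2$, a \emph{$t$-net} in $Y$ is a maximal subset of $Y$ whose distinct points satisfy $|z^{-1}z'|>t$. As $z$ runs over a $t$-net, the balls $zB(t)$ cover $Y$ and the balls $zB(t/2)$ are disjoint. By (\ref{growth}), the balls $zB(2t)$ therefore overlap at most $C$ times.

\begin{lem}\label{opnorm}
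Let $t\ge2$, and let $S\subset B(t)$ be a random set whose points are selected independently. Suppose that $w\ge\max(\E\#S,\log t)$, and put $\eta=\ind_S-\E\ind_S$. With probability at least $1-t^{-2}$,
\[
\|\varphi\ast\eta\|_2^2\le Cw\log t\,\|\varphi\|_2^2\qquad\text{for all }\varphi\in\ell^2(G).
\]
\end{lem}

\begin{proof}
For $u\in B(t)$, define $X_u:\ell^2(B(2t))\to\ell^2(B(t))$ by $X_u\varphi(y)=\eta(u)\varphi(yu^{-1})$. Apply (\ref{bernstein}) with $d_1+d_2\le Ct^d$ and $s=C(w\log t)^{1/2}$. With the stated probability, we obtain
\[
\|\varphi\ast\eta\|_{\ell^2(zB(t))}\le s\,\|\varphi\|_{\ell^2(zB(2t))}
\]
for $z=e$ and all $\varphi$, and hence for all $z$ by translation. Now square, and sum over a $t$-net in $G$.
\end{proof}

\begin{lem}\label{typical}
With probability $1$, the following hold for all large $j$:
\begin{align}
\|\varphi\ast\eta_j\|_2^2&\le Cjr_j\|\varphi\|_2^2&&\text{for all }\varphi\in\ell^2(G),\label{spectral}\\
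\#S_j&\le2r_j,\label{size}\\
\#(S_j\cap gS_j)&\le C(p_jr_j+j)&&\text{for all }g\ne e,\label{overlap}\\
\Big|\sum_v\eta_j(v)\sigma_j(gv)\Big|&\le Cp_j(jr_j)^{1/2}&&\text{for all }g\in G.\label{linear}
\end{align}
\end{lem}

\begin{proof}
By the Borel--Cantelli Lemma, it is enough to show that each line fails with probability $O(2^{-j})$. For (\ref{spectral}) this is Lemma \ref{opnorm}, and for (\ref{size}) it follows from the scalar case of (\ref{bernstein}).

In the last two lines, only the $O(2^{dj})$ elements $g\in B(2^{j+1})$ matter. The sum in (\ref{linear}) has independent mean zero terms bounded by $p_j$, and its variance is at most $p_j^2r_j$. So (\ref{bernstein}) and a union bound give (\ref{linear}).

The left side of (\ref{overlap}) equals $\sum_u\ind_{S_j}(u)\ind_{S_j}(g^{-1}u)$. Each term shares a selector variable with at most two others. As in \cite{LPR}, we may therefore divide the terms into three families of independent indicators. The sum of each family has mean and variance at most $p_jr_j$, and we conclude by (\ref{bernstein}) and a union bound again.
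\end{proof}

\subsection{A Sampling Argument}

The first lemma does not involve the random set. For $\Gamma\subset E\times E$, we call the sets $\{x':(x,x')\in\Gamma\}$ the \emph{rows} of $\Gamma$, and the sets $\{x:(x,x')\in\Gamma\}$ its \emph{columns}. The lemma says that a small sample is unlikely to undercount $\Gamma$ if the rows are short and the columns are nearly disjoint.

\begin{lem}\label{sampling}
Let $\#E=n\ge1$, let $\Gamma\subset E\times E$, and let $L,\Lambda\ge1$. Suppose that each row of $\Gamma$ has at most $L$ points, and that any two columns with different indices have at most $\Lambda$ points in common. Let $M$ be an integer with
\begin{equation}\label{samplesize}
M\ge L^2\qquad\text{and}\qquad M^2\ge2L^2\Lambda n.
\end{equation}
Choose $x_1,\dots,x_M,x_1',\dots,x_M'$ independently and uniformly from $E$, and set
\[
w_\Gamma:=\frac n{M^2}\,\#\{(i,k):(x_i,x_k')\in\Gamma\}.
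\]
Then $\#\Gamma/n\le4+\E\min(w_\Gamma,L)$.
\end{lem}

\begin{proof}
Put $\tau=M/L$, so that $\tau^2\ge2\Lambda n$, and call a column \emph{long} if it has more than $\tau$ points. Let $T$ be the sum of the sizes of the long columns. There are at most $T/\tau$ of them. If $\ell(x)$ is the number of long columns containing $x$, then the Cauchy--Schwarz inequality gives
\[
T^2\le n\sum_{x\in E}\ell(x)^2\le n\Big(T+\Lambda\frac{T^2}{\tau^2}\Big)\le nT+\frac{T^2}2 .
\]
Hence $T\le2n$.

Let $\Gamma'$ be what remains of $\Gamma$ when the long columns are deleted, and let $a:=\#\Gamma'/n=\E w_{\Gamma'}$. Then $\#\Gamma/n-2\le a\le L$. The events $(x_i,x_k')\in\Gamma'$ and $(x_{i'},x'_{k'})\in\Gamma'$ are independent unless $i=i'$ or $k=k'$. The rows of $\Gamma'$ have at most $L$ points and its columns at most $\tau$, so
\[
\operatorname{Var}w_{\Gamma'}\le\frac{n^2}{M^4}\Big(M^2\frac{\#\Gamma'}{n^2}+M^3\frac{L\,\#\Gamma'}{n^3}+M^3\frac{\tau\,\#\Gamma'}{n^3}\Big)\le\frac{Ln}{M^2}+\frac{L^2}M+\frac{L\tau}M\le3.
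\]
Since $w_\Gamma\ge w_{\Gamma'}$ and $L\ge a$, we have $\min(w_\Gamma,L)\ge a-|w_{\Gamma'}-a|$. Taking expectations gives $\E\min(w_\Gamma,L)\ge\#\Gamma/n-2-\sqrt3$.
\end{proof}

For the rest of this section we drop the subscript from $S_j,\sigma_j,\eta_j,p_j,r_j$, and we set
\[
Q:=B(2^{j+1}),\qquad L:=j^2,\qquad M:=\lfloor r/j^6\rfloor.
\]
We will split $S$ into two random halves, use one half to build test functions, and test them on the other. Let $\{\theta_u:u\in B(2^j)\}$ be independent variables, uniform on $\{0,1\}$ and independent of $\cS$. Put
\[
U:=\{u\in S:\theta_u=1\},\qquad V:=\{v\in S:\theta_v=0\}.
\]
For an integer $1\le n\le\#Q$ and a list $\mathbf x=(x_1,\dots,x_M,x_1',\dots,x_M')\in Q^{2M}$, define
\[
w_{n,\mathbf x}(u):=\frac n{M^2}\,\#\{(i,k):x_iu\in x_k'V\},
\]
and let
\[
Z:=\max_{n,\mathbf x}\ \sum_{u\in B(2^j)}\theta_u\,\eta(u)\min\big(w_{n,\mathbf x}(u),L\big).
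\]
We write $\E_\theta$ for the average over $\theta$ with $\cS$ held fixed.

\begin{lem}\label{union}
With probability $1$, we have $\E_\theta Z\le2r$ for all large $j$.
\end{lem}

\begin{proof}
Condition on $\theta$ and $V$. This fixes every $w_{n,\mathbf x}$, while the variables $\eta(u)$ with $\theta_u=1$ remain independent with their original laws. Each sum in the definition of $Z$ then has independent mean zero terms bounded by $L$, and variance at most $L^2r$. By (\ref{bernstein}), it exceeds $r$ with probability at most $2\exp(-r/(3L^2))$. There are $(\#Q)^{2M+1}\le\exp(Cr/j^5)$ such sums. Thus, for large $j$,
\[
\P(Z>r)\le\exp\big(-r/(4j^4)\big).
\]
Since $Z\le L\,\#B(2^j)$ and $r$ grows at least geometrically in $j$, it follows that $\E(Z-r)_+=O(2^{-j})$. By Markov's inequality, $\P(\E_\theta Z>2r)=O(2^{-j})$, and the Borel--Cantelli Lemma applies.
\end{proof}

\subsection{Proof of Proposition \ref{key}}

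Fix $\cS$ and a large $j$ for which the conclusions of Lemmas \ref{typical} and \ref{union} hold. After a left translation we may assume that $E\subset Q$. Let $n=\#E\ge1$, and put
\[
D:=\ind_E\ast\ind_S,\qquad\bar D:=\ind_E\ast\sigma,\qquad H:=\{y:D(y)>L\}.
\]
Then $\ind_E\ast\eta=D-\bar D$, and $\bar D\le pn\le C_0j\le L/2$. The main step is to show that
\begin{equation}\label{pairs}
\sum_{y\notin H}D(y)^2\le\langle D,\bar D\rangle+26rn.
\end{equation}

Fix $\theta$, and write $D_U=\ind_E\ast\ind_U$ and $D_V=\ind_E\ast\ind_V$. For $u\in U$, let
\[
\Gamma_u:=\{(x,x')\in E\times E:\ xu\in x'V\text{ and }xu\notin H\}.
\]
The row of $\Gamma_u$ indexed by $x$ is empty if $xu\in H$, and otherwise it has $D_V(xu)\le L$ points. In particular,
\[
\sum_{u\in U}\#\Gamma_u=\sum_{y\notin H}D_U(y)D_V(y).
\]
The column indexed by $x'$ lies in $x'Su^{-1}$. By (\ref{overlap}), two columns therefore have at most $\Lambda:=C(pr+j)$ points in common. Moreover,
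\[
2L^2\Lambda n\le C(j^5r+j^6/p),
\]
and by (\ref{geometric}) and (\ref{cubic}) the right side is $o(r^2/j^{12})$. Also $M\ge L^2$ for large $j$. Thus (\ref{samplesize}) holds once $j$ exceeds a bound that does not depend on $E$.

Let $\mathbf x$ be uniformly distributed on $E^{2M}$. We have $w_{\Gamma_u}\le w_{n,\mathbf x}(u)$, so Lemma \ref{sampling} and the definition of $Z$ give
\begin{align*}
\frac1n\sum_{u\in U}\#\Gamma_u&\le4\,\#U+\E_{\mathbf x}\sum_u\theta_u\ind_S(u)\min\big(w_{n,\mathbf x}(u),L\big)\\
&\le4\,\#U+Z+\sum_u\theta_u\sigma(u)\,\E_{\mathbf x}w_{n,\mathbf x}(u).
\end{align*}
Since $\E_{\mathbf x}w_{n,\mathbf x}(u)=\frac1n\sum_{x\in E}D_V(xu)$, this says that
\[
\sum_{y\notin H}D_U(y)D_V(y)\le n(4\,\#U+Z)+\sum_y\sum_{u,v}\theta_u(1-\theta_v)\,\sigma(u)\ind_S(v)\,\ind_E(yu^{-1})\ind_E(yv^{-1}).
\]
Now average over $\theta$. The mean of $\theta_u(1-\theta_v)$ is $1/4$ if $u\ne v$, and $0$ if $u=v$. Using Lemma \ref{union}, we obtain
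\[
\frac14\sum_{y\notin H}D(y)(D(y)-1)\le n(2\,\#S+2r)+\frac14\langle D,\bar D\rangle.
\]
As $\sum_yD(y)=n\,\#S$ and $\#S\le2r$, this proves (\ref{pairs}).

It remains to subtract the mean and to account for $H$. On $H$ we have $D\le2(D-\bar D)$, so (\ref{spectral}) gives $\sum_{y\in H}D(y)^2\le Cjrn$. Since $D>j^2$ on $H$ and $\bar D\le C_0j$, it follows that
\begin{equation}\label{high}
j^2\,\#H\le Crn\qquad\text{and}\qquad\sum_{y\in H}D(y)\bar D(y)\le Crn.
\end{equation}
Next, by (\ref{linear}) and the bound $pn\le C_0j$,
\begin{equation}\label{cross}
|\langle D-\bar D,\bar D\rangle|=\Big|\sum_{x,x'\in E}\sum_v\eta(v)\,\sigma\big((x')^{-1}xv\big)\Big|\le Cn^2p(jr)^{1/2}\le Crn.
\end{equation}
Expanding the square and using (\ref{pairs}), (\ref{high}) and (\ref{cross}), we find that
\begin{align*}
\sum_{y\notin H}(D(y)-\bar D(y))^2&\le\sum_{y\notin H}D(y)^2-2\langle D,\bar D\rangle+2\sum_{y\in H}D(y)\bar D(y)+\langle\bar D,\bar D\rangle\\
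&\le26rn-\langle D-\bar D,\bar D\rangle+2\sum_{y\in H}D(y)\bar D(y)\ \le\ Crn.
\end{align*}
The points of $H$ contribute at most $j^2\#H\le Crn$ to the sum in the proposition. This completes the proof. \qed

\begin{remark}
Up to logarithms, Lemma \ref{sampling} needs $M\ge n^{1/2}$ and Lemma \ref{union} needs $M\le r$. The argument therefore stops at sets of $r^2$ points. The maximal inequality involves sets of $1/p$ points, and $1/p\approx r^2$ exactly when $\gamma=2d/3$.
\end{remark}

\section{\bf Random Averages for Group Actions}\label{actions}

\subsection{A Maximal Inequality on the Group}

For $j\ge1$, let $\mu_j:=r_j^{-1}\ind_{S_j}$ and $\nu_j:=r_j^{-1}\eta_j$, and let $\mu_0:=\ind_{B(1)}$. In order to treat Theorems \ref{main} and \ref{loglog} together, we set
\[
\Phi(s):=\begin{cases}s&\text{if (\ref{hyp}) holds,}\\ s\log\log(16+s)&\text{otherwise.}\end{cases}
\]
From now on, constants may also depend on $\cS$.

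\begin{thm}\label{maximal}
With probability $1$, there is a constant $C$ such that for every finitely supported $\varphi\ge0$ on $G$,
\[
\#\{y:\sup_{j\ge0}\varphi\ast\mu_j(y)>1\}\le C\sum_x\Phi(\varphi(x)).
\]
\end{thm}

\begin{proof}
The decomposition by height follows \cite{Ch11} and \cite{BCK}. Choose $j_0$ so that (\ref{geometric}) and the conclusions of Lemma \ref{typical} hold for $j\ge j_0$, and likewise that of Proposition \ref{key} if (\ref{hyp}) is assumed. Markov's inequality takes care of the finitely many $j<j_0$, so we consider only $j\ge j_0$.

Replace $\varphi$ by $3\varphi$ with its nonzero values rounded up to powers of $2$. Since $\Phi(6s)\le C\Phi(s)$, it now suffices to bound the set where $\sup_j\varphi\ast\mu_j>3$, for
\[
\varphi=\sum_{k\in\Z}2^k\ind_{E_k}
\]
with the $E_k$ disjoint. We first remove two exceptional sets,
\[
\cE_1:=\Big\{y:\sum_{x\in yB(t)}\varphi(x)>\#B(t)\text{ for some }t\ge1\Big\},\qquad
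\cE_2:=\bigcup_j\{x:\varphi(x)>r_j\}\,S_j.
\]
The Vitali covering lemma and (\ref{growth}) give $\#\cE_1\le C\|\varphi\|_1$. By (\ref{size}) and (\ref{geometric}),
\[
\#\cE_2\le\sum_x\ \sum_{j:\,r_j<\varphi(x)}2r_j\le C\|\varphi\|_1.
\]

Let $\varphi_j'$ be the part of $\varphi$ where $\varphi\le r_j/j$, and $\varphi_j''$ the part where $r_j/j<\varphi\le r_j$. Outside $\cE_1$ we have $r_j^{-1}\varphi\ast\sigma_j\le1$. Outside $\cE_2$, the values of $\varphi$ above $r_j$ do not contribute to $\varphi\ast\mu_j$. Hence
\[
\varphi\ast\mu_j(y)\le1+|\varphi_j'\ast\nu_j(y)|+|\varphi_j''\ast\nu_j(y)|\qquad\text{for }y\notin\cE_1\cup\cE_2.
\]
By (\ref{spectral}) and (\ref{geometric}),
\[
\sum_j\#\{y:|\varphi_j'\ast\nu_j(y)|>1\}\le C\sum_x\varphi(x)^2\sum_{j:\,r_j/j\ge\varphi(x)}\frac j{r_j}\le C\|\varphi\|_1.
\]
It remains to bound $\sum_j\#Y_j$, where $Y_j:=\{y\notin\cE_1:|\varphi_j''\ast\nu_j(y)|>1\}$.

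\medskip
\noindent\emph{General profiles.} Since $\|\nu_j\|_1\le3$, we have $\#Y_j\le3\|\varphi_j''\|_1$. Given $s>0$, suppose that $j_1\le j_2$ both satisfy $r_j/j<s\le r_j$. Then (\ref{geometric}) gives $b^{j_2-j_1}\le r_{j_2}/r_{j_1}<j_2\le C\log(2+s)$. So there are at most $C\log\log(16+s)$ such indices, and
\[
\sum_j\#Y_j\le C\sum_x\varphi(x)\log\log(16+\varphi(x)).
\]

\medskip
\noindent\emph{Profiles satisfying (\ref{hyp}).} For $r_j/j<2^k\le r_j$, define on $G\setminus\cE_1$ the function
\[
\psi_{j,k}:=\min\big(|2^k\ind_{E_k}\ast\nu_j|,\,1\big)\le\frac{2^k}{r_j}\min\big(|\ind_{E_k}\ast\eta_j|,\,j\big).
\]
Let $z$ belong to a $2^j$-net in $G\setminus\cE_1$, and put $E=E_k\cap zB(2^{j+1})$. Then $\ind_{E_k}\ast\eta_j=\ind_E\ast\eta_j$ on $zB(2^j)$. Because $z\notin\cE_1$, we have $2^k\#E\le\#B(2^{j+1})$, and so
\[
p_j\#E\le C_0r_j2^{-k}\le C_0j.
\]
Thus Proposition \ref{key} applies to $E$. Summing over the net, we get
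\[
\|\psi_{j,k}\|_2^2\le C\,\frac{2^k}{r_j}\cdot2^k\#E_k.
\]
On $Y_j$ we have $\sum_k\psi_{j,k}\ge1$. The triangle inequality and the Cauchy--Schwarz inequality now give
\[
\#Y_j\le\Big(\sum_k\|\psi_{j,k}\|_2\Big)^2\le C\sum_{k:\,2^k\le r_j}\Big(\frac{2^k}{r_j}\Big)^{1/2}2^k\#E_k.
\]
By (\ref{geometric}), the sum of the right side over $j$ is at most $C\sum_k2^k\#E_k=C\|\varphi\|_1$.
\end{proof}

\subsection{Proof of Theorems \ref{main} and \ref{loglog}}

What remains is standard. We use Calder\'on's transference principle \cite{Cal} in the following form. For finitely supported $\kappa$, write $T_\kappa f(x):=\sum_g\kappa(g)f(T_gx)$.

\begin{lem}\label{transfer}
Let $\kappa_1,\dots,\kappa_J$ be finitely supported functions on $G$, and let $\Psi_1,\Psi_2:[0,\infty)\to[0,\infty)$ be Borel functions with $\Psi_2(0)=0$. Suppose that
\[
\sum_y\Psi_1\big(\max_i|\varphi\ast\kappa_i(y)|\big)\le\sum_y\Psi_2(\varphi(y))
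\]
for all finitely supported $\varphi\ge0$. Then $\int_X\Psi_1(\max_i|T_{\kappa_i}f|)\,dm\le\int_X\Psi_2(f)\,dm$ for every action and every measurable $f:X\to[0,\infty)$.
\end{lem}

\begin{proof}
Let $B(t_0)$ contain the supports of the $\kappa_i$. For $x\in X$, apply the hypothesis to $\varphi(g)=f(T_{g^{-1}}x)\ind_{B(t+t_0)}(g)$. For $y\in B(t)$ we have $\varphi\ast\kappa_i(y)=T_{\kappa_i}f(T_{y^{-1}}x)$. Integrate in $x$, divide by $\#B(t)$, and let $t\to\infty$, using (\ref{growth}).
\end{proof}

Let $F_t=B(t)$, or $F_t=B(t)\cap\N$ in the one-sided case, and let $W_t:=\sum_{g\in F_t}\pi(|g|)$. Then $W_t\ge c\,\pi(t)t^d$ for $t\ge1$. Hence $W_t\ge c\,r_j$ for $t\ge2^{j-1}$, and $W_t$ grows at least like a positive power of $t$.

Suppose first that $f\ge0$ is bounded. Since $\pi$ is nonincreasing, the average
\begin{equation}\label{mean}
\frac1{W_t}\sum_{g\in F_t}\pi(|g|)f(T_gx)
\end{equation}
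is a convex combination of the ordinary averages over the sets $F_s$, $s\le t$. The weight given to any bounded range of $s$ tends to $0$, because $W_t\to\infty$. So (\ref{mean}) converges a.e., by Tempelman's theorem or, in the one-sided case, Birkhoff's.

Put $t_k=\exp(\sqrt k)$ and $N_k=\#(\cS\cap B(t_k))$. By the Borel--Cantelli Lemma, with probability $1$ the conclusion of Lemma \ref{opnorm} holds for $\cS\cap B(t_k)$, with $w=W_{t_k}$, for all large $k$. This event does not depend on the action. By Lemma \ref{transfer}, the difference between $(N_k/W_{t_k})A_{N_k}f$ and the average (\ref{mean}) at $t=t_k$ has squared $L^2$ norm at most $C\|f\|_2^2\log t_k/W_{t_k}$. This is summable in $k$, so the difference tends to $0$ a.e.

Taking $f=1$ shows that $N_k/W_{t_k}\to1$, and it follows that $A_{N_k}f$ converges a.e. Since $t_{k+1}/t_k\to1$, (\ref{growth}) gives
\[
W_{t_{k+1}}-W_{t_k}\le\pi(t_k)\big(\#B(t_{k+1})-\#B(t_k)\big)=o(W_{t_k}).
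\]
Thus $N_{k+1}/N_k\to1$. As $f\ge0$, the full sequence $A_Nf$ converges a.e.

Now let $f\ge0$ satisfy $\int_X\Phi(f)\,dm<\infty$. The asymptotics just obtained, together with the bound $\sum_{i\le j}r_i\le Cr_j\le CW_t$ for $t\ge2^{j-1}$, show that $\sup_NA_Nf\le C\sup_jT_{\mu_j}f$. Theorem \ref{maximal}, Lemma \ref{transfer} and monotone convergence therefore give
\begin{equation}\label{modular}
m\{x:\sup_NA_Nf(x)>\lambda\}\le C\int_X\Phi(f/\lambda)\,dm .
\end{equation}
Under (\ref{hyp}), this is the weak $(1,1)$ inequality of Theorem \ref{main}.

In either case, the averages of $f\ind_{\{f\le R\}}$ converge a.e.\ for each $R$. Applying (\ref{modular}) to $f\ind_{\{f>R\}}$, we get
\[
m\{x:\limsup_NA_Nf(x)-\liminf_NA_Nf(x)>\lambda\}\le C\int_{\{f>R\}}\Phi(f/\lambda)\,dm,
\]
and the right side tends to $0$ as $R\to\infty$. So $A_Nf$ converges a.e., and general $f$ follow by linearity. \qed

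\medskip
Theorem \ref{Zd} is the case of Theorem \ref{main} in which $\pi(t)=2^{-\gamma\lfloor\log_2t\rfloor}$ for $t\ge1$.

\section{\bf Random Sequences of Superpolynomial Growth}\label{super}

Additive independence has been used before to defeat maximal inequalities; see Quas and Wierdl \cite{QW} for sequences independent over the rationals. In $L^1$, it turns out to be enough to exclude short relations.

Let $a_1<a_2<\cdots$ be positive integers. A \emph{relation of length $l$} is an identity $\pm a_{k_1}\pm\dots\pm a_{k_l}=0$ with $l\ge1$ and $k_1<\dots<k_l$. The \emph{weak-type constant} of the sequence is the least $C\in[0,\infty]$ such that
\[
\#\Big\{y\in\Z:\sup_N\frac1N\sum_{k=1}^N\varphi(y+a_k)\ge1\Big\}\le C\|\varphi\|_1
\]
for all finitely supported $\varphi\ge0$.

\subsection{A Family of Test Functions}

\begin{lem}\label{test}
Let $K\ge1$ be an integer. If the sequence has only finitely many relations of length at most $2^{K+2}$, then its weak-type constant is at least $K/4$.
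\end{lem}

\begin{proof}
Choose an integer $h\ge4$ larger than every index that occurs in one of these relations. For $1\le i\le K$, let $I_i=\{k:2^{i-1}h<k\le2^ih\}$. Let $\cJ_0$ be the family of sets $J\subset I_1\cup\dots\cup I_K$ such that $\#(J\cap I_i)=2^i-1$ for every $i$. For $1\le i\le K$, let $\cJ_i$ be the family of sets obtained from a member of $\cJ_0$ by adding one new point of $I_i$. Then
\[
\frac{\#\cJ_i}{\#\cJ_0}=\binom{2^{i-1}h}{2^i}\Big/\binom{2^{i-1}h}{2^i-1}=\frac{2^{i-1}h-2^i+1}{2^i}\ge\frac h4.
\]
All of these sets have at most $2^{K+1}$ elements. By the choice of $h$, the sums $s(J):=\sum_{k\in J}a_k$ are therefore distinct as $J$ runs over $\cJ_0\cup\dots\cup\cJ_K$.

Let $\varphi$ equal $h$ at the points $-s(J)$ with $J\in\cJ_0$, and $0$ elsewhere, so that $\|\varphi\|_1=h\,\#\cJ_0$. Suppose that $y=-s(J)$ with $J\in\cJ_i$ and $i\ge1$. For each of the $2^i$ indices $k\in J\cap I_i$, we have $y+a_k=-s(J\setminus\{k\})$, and so $\varphi(y+a_k)=h$. Hence
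\[
\frac1{2^ih}\sum_{k=1}^{2^ih}\varphi(y+a_k)\ge1.
\]
The number of such $y$ is $\sum_{i=1}^K\#\cJ_i\ge K\|\varphi\|_1/4$.
\end{proof}

\subsection{Proof of Theorem \ref{bad}}

Suppose that $\sigma_n=O(n^{-1+\epsilon})$, where $\epsilon>0$ and $l\epsilon<1$. In a relation of length $l$, the largest term is determined by the signs and the other terms. The expected number of such relations whose largest term lies in $[2^i,2^{i+1})$ is therefore at most
\[
2^l\Big(\sum_{n<2^{i+1}}\sigma_n\Big)^{l-1}\sup_{n\ge2^i}\sigma_n=O\big(2^{i(l\epsilon-1)}\big).
\]
This is summable in $i$, so with probability $1$ there are only finitely many relations of length $l$.

Under the hypotheses of Theorem \ref{bad}, the sequence is almost surely infinite, and the argument above applies to every $l$. By Lemma \ref{test}, the weak-type constant is almost surely infinite.

Fix such a sequence, and let $T$ be as in the theorem. If $\sup_N|A_Nf|$ were finite a.e.\ for every $f\in L^1$, then Sawyer's theorem \cite{Saw} would show that this maximal operator is of weak type $(1,1)$. Rokhlin's lemma would then carry that inequality to $\Z$, a contradiction. \qed

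\begin{remark}
For $\sigma_n=n^{-\gamma}$, the same argument applies whenever $2^{K+2}(1-\gamma)<1$. So the weak-type constant is almost surely at least $\frac14\big(\log_2\frac1{1-\gamma}-3\big)$. Any maximal inequality that holds for all $\gamma<1$ must therefore deteriorate as $\gamma\to1$.
\end{remark}

\begin{question}
Does Theorem \ref{Zd} hold for $2d/3\le\gamma<d$? The hypothesis (\ref{hyp}) enters our proof only through Proposition \ref{key}, so it would suffice to prove that proposition for every profile.
\end{question}

\end{document}
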